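\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gr}{gr}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\title{Volume densities, factoriality and Sasaki-Einstein manifolds}
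\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

We determine the largest volume density of a klt singularity which is not factorial. In each dimension $4k+1$, we also determine the largest volume of a Sasaki-Einstein manifold with non-zero second Betti number. Both results come from a sharp inequality which measures how much normalized volume is lost when a subvariety is contracted to a point.

A closed Riemannian manifold $M$ of dimension $2n-1$ is Sasaki-Einstein if its metric cone is Ricci-flat K\"ahler. By Bishop's theorem, its volume is at most that of the unit sphere $S^{2n-1}$. A basic problem is to find how much smaller the volume must be when $M$ has non-trivial topology. Put
\begin{equation}\label{eq:b}
b(n,z)=\binom{n-1}{z}\frac{(z+1)^z\,(n-z)^{n-z}}{n^n},\qquad
\beta_n=b\big(n,\lfloor n/2\rfloor\big).
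\end{equation}

\begin{theo}\label{th:SE}
Let $M$ be a Sasaki-Einstein manifold of dimension $2n-1$ with $b_2(M)>0$. Then
$$\Vol(M)\,\le\,\beta_n\,\Vol(S^{2n-1}).$$
If $n=2k+1$, equality holds exactly when $M$ is the circle bundle of $\cO(-1,-1)$ over $\PP^k\times\PP^k$ with its homogeneous Sasaki-Einstein metric.
\end{theo}

The Reeb field may be irregular. We have $\beta_3=16/27$, and $\beta_n\sim e/\sqrt{2\pi n}$ as $n\to\infty$. For $n=2k$ we do not claim that the bound is optimal. The cone over a smooth hyperplane section of $\PP^k\times\PP^k$ has density $4^{-k}\binom{2k}{k}$, so in that case the bound is within a factor $e/2$ of the optimal one.

The volume ratio has an algebraic counterpart, introduced by C. Li \cite{Li18}. Let $x\in(X,\Delta)$ be an $n$-dimensional complex klt singularity, where $\Delta$ is an effective $\QQ$-divisor. Its \emph{density} is
\begin{equation}\label{eq:theta}
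\theta(x,X,\Delta)=n^{-n}\inf_v A_{X,\Delta}(v)^n\,\vol(v).
\end{equation}
Here $v$ runs over the valuations centered at $x$, $A_{X,\Delta}$ is the log discrepancy, and $\vol(v)=\lim_{T\to\infty} n!\,T^{-n}\dim\cO_{X,x}/\{v\ge T\}$.

\begin{theo}\label{th:fact}
Let $x\in(X,\Delta)$ be a klt singularity of density $\theta$.
\begin{enumerate}
\item[(1)] If $\theta>16/27$, then $\cO_{X,x}$ is factorial.
\item[(2)] If $\theta>1/2$, then $\cO_{X,x}$ is Gorenstein.
\item[(3)] Let $D$ be a Weil divisor on $X$. If the locus where $D$ is not $\QQ$-Cartier has an irreducible component of codimension $m$ through $x$, then $\theta\le\beta_m$.
\end{enumerate}
\end{theo}

The constants in (1) and (2) are optimal for every $n\ge3$. They are attained by the products of $\CC^{n-3}$ with the three-dimensional node and with $\CC^3/\{\pm1\}$. The constant in (3) is optimal for every odd $m$.

Let us compare these statements with earlier work. Spotti and Sun \cite{SS} conjectured that a singular point with $\Delta=0$ has density at most $2(1-1/n)^n$, which is the density of the ordinary double point. Liu and Xu proved this for threefolds \cite{LX}, and a proof in all dimensions is given in a recent preprint of OpenAI \cite{OAI}. That bound increases to $2/e$, whereas $\beta_n$ tends to zero. The constant $16/27$ was obtained for toric singularities by Moraga and S\"u\ss\ \cite{MS} through convex geometry, and Li, Miao and Zhang \cite{LMZ} extended their estimate to toric pairs. Statement (2) was known when $K_X$ is assumed to be $\QQ$-Cartier \cite{SS,XZ}. Without that assumption, it lets us pass from the boundary-free theorem of \cite{OAI} to arbitrary pairs.

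\begin{coro}\label{co:ODP}
Let $x\in(X,\Delta)$ be a klt singularity of dimension $n$, with $X$ singular at $x$. Then $\theta(x,X,\Delta)\le2(1-1/n)^n$. Equality holds exactly when $x$ is an ordinary double point and $\Delta=0$ near $x$.
\end{coro}

This corollary is the only place where \cite{OAI} is used.

Now we state the inequality behind these results. Let $\pi:Y\to X$ be a birational morphism from a normal variety, and write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$. For a subvariety $Z\subset Y$, let $\theta_Z$ be the density of the germ of $(Y,\Delta_Y)$ transversal to $Z$; the precise definition is in Section 2. It is at most $1$ if $\Delta_Y$ is effective.

\begin{theo}\label{th:main}
If $Z\subset\pi^{-1}(x)$ is a subvariety of dimension $z\ge1$, then
$$\theta(x,X,\Delta)\,\le\,b(n,z)\,\theta_Z.$$
\end{theo}

Liu and Xu \cite{LX} showed that a crepant contraction strictly lowers the density, without estimating the loss. When $Z$ is a divisor, Theorem \ref{th:main} reads $\theta\le A_{X,\Delta}(Z)/n$. This is the inequality recently proved by Han \cite{Han} in answer to a question of Li, Liu and Xu. Our applications need the opposite situation, in which $\pi$ is small and $z$ is about $n/2$.

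The proof tests the minimizer of \eqref{eq:theta} against a valuation at a generic point of $Z$. Testing at a point goes back to Fujita \cite{Fu18}, and cones of leading Taylor exponents also appear in \cite{OAI}. The main observation here is that the leading exponents of \emph{every} ideal of $\cO_{X,x}$ can be lowered in the directions along $Z$. We see this by differentiating with respect to the point, an idea taken from Ein, K\"uchle and Lazarsfeld \cite{EKL}. Chebyshev's integral inequality then produces the constant $b(n,z)$.

Section 2 collects the known results that we use. Section 3 contains the integral inequality, and Section 4 the study of leading exponents. Theorem \ref{th:main} is proved in Section 5, Theorem \ref{th:fact} and its corollary in Section 6, and Theorem \ref{th:SE} in Section 7.

\section{Normalized volumes and transversal germs}

Let $x\in(X,\Delta)$ be a klt singularity of dimension $n$ and density $\theta$, with maximal ideal $\fm$. For a graded sequence $\fa_\bullet$ of $\fm$-primary ideals, write
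$$e(\fa_\bullet)=\lim_{m\to\infty} n!\,m^{-n}\dim\cO_{X,x}/\fa_m,\qquad
\lct(\fa_\bullet)=\lim_{m\to\infty} m\cdot\lct(X,\Delta;\fa_m).$$
We will use the following facts.

\medskip\noindent
{\bf N1}. We have $0<\theta\le1$, and $\theta=1$ only if $X$ is smooth at $x$ (\cite{Li18}, \cite[Appendix A]{LX}).

\medskip\noindent
{\bf N2}. The infimum in \eqref{eq:theta} is attained \cite{Bl}, by a valuation which is unique up to scaling \cite{XZ}.

\medskip\noindent
{\bf N3}. We have $n^n\theta=\inf_{\fa_\bullet}\lct(\fa_\bullet)^n\,e(\fa_\bullet)$, and it suffices to use divisorial valuations in \eqref{eq:theta} (\cite{Liu}, see also \cite{LiXu}).

\medskip\noindent
{\bf N4}. If $\fc_m=\sum_{i=0}^m\fa_i\cap\fb_{m-i}$, then $\lct(\fc_\bullet)\le\lct(\fa_\bullet)+\lct(\fb_\bullet)$ \cite[Section 3]{XZ}.

\medskip\noindent
{\bf N5}. A $\QQ$-Cartier Weil divisor has Cartier index at most $1/\theta$ at $x$ \cite{XZ}.

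\medskip\noindent
{\bf N6}. The density is a lower semicontinuous function of the closed point, for the Zariski topology \cite{BL}.

\medskip
Let $\kk$ be an algebraically closed extension of $\CC$ of finite transcendence degree. Over any countable algebraically closed subfield of $\CC$, the fields $\kk$ and $\CC$ are isomorphic. Hence the facts above hold over $\kk$, and the density does not change under base change to $\kk$.

Next we recall how multiplicities are computed from convex sets. Let $\cO$ be the local ring of an $n$-dimensional normal variety at a closed point. Let $\ini:\cO\setminus\{0\}\to\NN^n$ be a valuation with one-dimensional leaves, whose value semigroup $\Gamma$ generates a lattice $\Lambda$ of rank $n$. Assume that for some constant $r_0$,
\begin{equation}\label{eq:good}
|\ini(g)|\ge r_0m\quad\Longrightarrow\quad g\in\fm^m.
\end{equation}
Here and below, $|\cdot|$ is the sum of the coordinates. Let $K$ be the closed convex cone spanned by $\Gamma$, and put
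$$P(\fa_\bullet)=\overline{\bigcup_{m\ge1}\tfrac1m\ini(\fa_m\setminus\{0\})}.$$

\medskip\noindent
{\bf N7}. The set $P=P(\fa_\bullet)$ is convex, $P+K\subset P$, and $K\setminus P$ is bounded. For the measure in which $\Lambda$ has covolume one, $e(\fa_\bullet)=n!\,\vol(K\setminus P)$ \cite{KK14}.

\medskip
Finally we define $\theta_Z$. Let $\pi:Y\to X$ be as in the introduction, and let $Z\subset Y$ be any subvariety of dimension $z$ and codimension $c=n-z\ge1$. Choose $t_1,\dots,t_z\in\cO_{Y,Z}$ which restrict to a transcendence basis of $\CC(Z)$. They define a map $t$ from a neighborhood of the generic point of $Z$ to $\mathbb A^z$. Let $\kk$ be an algebraic closure of $\CC(\mathbb A^z)$. The geometric generic fiber $\Sigma$ of $t$ is normal of dimension $c$ over $\kk$. Choose a closed point $p\in\Sigma$ lying over the generic point of $Z$.

We call $p\in(\Sigma,\Delta_Y|_\Sigma)$ a \emph{transversal germ} of $Z$, and set
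$$\theta_Z=c^{-c}\inf_F A(F)^c\,\vol(\ord_F),$$
where $F$ runs over the prime divisors over $\Sigma$ with center $p$. This makes sense even if $\Delta_Y$ is not effective. If $\Delta_Y$ is effective, the germ is klt and $\theta_Z$ is its density. All our statements hold for every choice of $t$ and $p$.

\section{An inequality on convex cones}

Let $n=c+z$ with $c,z\ge1$, and write points of $\RR^n$ as $(\mu,\alpha)\in\RR^c\times\RR^z$. We use any Haar measure on $\RR^c$ and the standard one on $\RR^z$. Fix a linear function $\ell(\mu)$ with positive coefficients, and put
$$w(\mu,\alpha)=\ell(\mu)+|\alpha|.$$

\begin{prop}\label{pr:cone}
Let $K\subset\RR^n_{\ge0}$ be a closed convex cone with non-empty interior which is stable under $(\mu,\alpha)\mapsto(\mu,0)$, and let $C$ be its projection to $\RR^c$. Let $G:K\to[0,\infty)$ be measurable and homogeneous of degree one, with $\{G\le1\}$ bounded. Assume that
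\begin{equation}\label{eq:mono}
G(\mu,r\alpha)\ge G(\mu,\alpha)\qquad\text{for }(\mu,\alpha)\in K,\ \ 0\le r\le1,
\end{equation}
and that
\begin{equation}\label{eq:moment}
\int_Kw\,e^{-G}\le n\int_Ke^{-G}.
\end{equation}
Then
$$\int_Ke^{-G}\,\le\,b(n,z)\int_Ce^{-\ell}.$$
If equality holds, then $G=\frac nc\,\ell$ almost everywhere on $K$.
\end{prop}

\begin{proof}
Write $\alpha=r\omega$ with $|\omega|=1$. Then $d\alpha=r^{z-1}dr\,d\omega$, where $d\omega$ has total mass $1/(z-1)!$. For $\mu\in C$, the set of $r$ with $(\mu,r\omega)\in K$ is an interval $[0,\rho(\mu,\omega)]$. It is bounded, because $G\le G(\mu,0)$ along it. Define a homogeneous function of degree one on $K\cap\{\alpha\ne0\}$ by
$$h(\mu,r\omega)=\ell(\mu)+\frac z{z+1}\,\rho(\mu,\omega).$$

By \eqref{eq:mono}, $e^{-G(\mu,r\omega)}$ is non-decreasing in $r$. The mean of $r$ for the measure $r^{z-1}dr$ on $[0,\rho]$ is $z\rho/(z+1)$. So Chebyshev's integral inequality gives
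$$\int_0^\rho r\,e^{-G}\,r^{z-1}dr\ \ge\ \frac{z\rho}{z+1}\int_0^\rho e^{-G}\,r^{z-1}dr.$$
Let $I=\int_Ke^{-G}$, and let $\mathbb E$ denote the mean for the probability measure $I^{-1}e^{-G}$. We have just shown $\mathbb E\,h\le\mathbb E\,w$, and $\mathbb E\,w\le n$ by \eqref{eq:moment}. Homogeneity gives $\mathbb E\,G=n$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\int_Ke^{-h}=I\cdot\mathbb E\,e^{G-h}\ \ge\ I.
\end{equation}

It remains to estimate the left side. Write $\mu=sq$ with $\ell(q)=1$. Then $d\mu=s^{c-1}ds\,dq$, where $dq$ has total mass $\frac1{(c-1)!}\int_Ce^{-\ell}$. Put $y=\frac z{z+1}\rho(q,\omega)$, so that $h=s(1+y)$. Integrating first in $r$ and then in $s$, we find
$$\int_Ke^{-h}=\frac{(n-1)!}{z}\Big(\frac{z+1}z\Big)^z\iint\frac{y^z}{(1+y)^n}\,dq\,d\omega.$$
The integrand is at most $z^zc^c/n^n$, with equality only at $y=z/c$. Therefore
$$\int_Ke^{-h}\le\frac{(n-1)!}{z!\,(c-1)!}\,\frac{(z+1)^zc^c}{n^n}\int_Ce^{-\ell}=b(n,z)\int_Ce^{-\ell}.$$

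If equality holds throughout, then $y=z/c$ almost everywhere, that is, $h=\frac nc\ell$. Moreover $G-h$ is almost everywhere constant by \eqref{eq:jensen}, and the constant is zero by homogeneity.
\end{proof}

\section{Expansions at a generic point}

In this section $X=\Spec R$ is affine, and $Z\subset Y$ has dimension $z\ge1$ and codimension $c\ge1$. We do not yet assume that $Z$ is contracted. Let $p\in\Sigma$ be a transversal germ over $\kk$, and fix $\epsilon>0$.

First we choose a valuation on $\Sigma$. Take a divisor $F$ which nearly computes $\theta_Z$, a log resolution on which it appears, and coordinates $s_1,\dots,s_c$ at a general point of $F=\{s_1=0\}$. The monomial valuation with weights $(1,\delta,\dots,\delta)$ dominates $\ord_F$, so its volume is at most $\vol(\ord_F)$. Its log discrepancy is $A(F)+(c-1)\delta$. Taking $\delta>0$ small and rescaling, we get a monomial valuation $v$ centered at $p$, given by $v(s^\mu)=\ell(\mu)$, such that
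\begin{equation}\label{eq:v}
A(v)=c,\qquad\vol(v)\le\theta_Z+\epsilon.
\end{equation}
If $Y$ is smooth and $\Delta_Y=0$ at the generic point of $Z$, we can instead let $s_1,\dots,s_c$ generate the ideal of $Z$ there and take $\ell(\mu)=|\mu|$. Then $\vol(v)=1$.

These data are defined over a finite extension of $\CC(\mathbb A^z)$. Spreading them out, we obtain a smooth complex variety $U$ with a dominant, generically finite morphism $\phi:U\to Y\to X$. After shrinking $U$, it has the following properties. The map $(s,t):U\to\mathbb A^n$ is \'etale, the subvariety $Z'=\{s=0\}$ dominates $Z$, and
$$\phi^*(K_X+\Delta)=K_U+\sum_{i=1}^c(1-a_i)\{s_i=0\},\qquad\ell(a_1,\dots,a_c)=c.$$

The embedding $\CC(Z')\subset\kk$ defines a closed point $y$ of $U_\kk=U\times_\CC\kk$. Let $x'\in X_\kk$ be its image. Put $\tau_i=t_i(y)\in\kk$ and $u_i=t_i-\tau_i$. The $\tau_i$ form a transcendence basis of $\kk$ over $\CC$. Taylor expansion at $y$ gives an embedding
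$$R_\kk=R\otimes_\CC\kk\ \hookrightarrow\ \kk[[s,u]].$$
Order the monomials $s^\mu u^\alpha$ by the weight $w(\mu,\alpha)=\ell(\mu)+|\alpha|$, breaking ties lexicographically. For $g\ne0$, let $\ini(g)$ be the smallest exponent occurring in $g$, and put $\nu(g)=w(\ini(g))$. Let $\Gamma=\ini(R_\kk\setminus\{0\})$. This is also the value semigroup of the local ring at $x'$.

The pull-back by $\phi$ of a log canonical pair is sub-log canonical \cite[Proposition 5.20]{KM}. On $U_\kk$, the monomial valuation $\nu$ has log discrepancy $c+z=n$. Hence, at $x'$,
\begin{equation}\label{eq:lct}
\lct\big(\{\nu\ge m/\lambda\}_{m\in\NN}\big)\le\lambda n\qquad\text{for all }\lambda>0.
\end{equation}

The next lemma is where we use that $y$ is generic.

\begin{lemm}\label{le:lower}
Let $\fa\subset R$ be an ideal. If $(\mu,\alpha)$ is the leading exponent of an element of $\fa R_\kk$ and $\alpha_i>0$, then so is $(\mu,\alpha-e_i)$. In particular, so is $(\mu,0)$.
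\end{lemm}

\begin{proof}
The derivation $\partial/\partial\tau_i$ extends uniquely to a derivation $\partial_i$ of $\kk$. Let it act on $\kk[[s,u]]$ through the coefficients, and put
$$D_i=\partial_i-\frac{\partial}{\partial u_i}.$$
This derivation kills $\CC$, every $s_j$, and every $t_j=\tau_j+u_j$. Since $R$ is algebraic over $\CC(s,t)$, it kills $R$. So $D_i$ restricts to $1\otimes\partial_i$ on $R_\kk$, and it preserves $\fa R_\kk=\fa\otimes\kk$.

Let $g\in\fa R_\kk$ have leading exponent $(\mu,\alpha)$ with $\alpha_i>0$. Every monomial of $\partial_ig$ has weight at least $\nu(g)$. The leading exponent of $\partial g/\partial u_i$ is $(\mu,\alpha-e_i)$, of weight $\nu(g)-1$. Thus $\ini(D_ig)=(\mu,\alpha-e_i)$.
\end{proof}

Let $\Gamma_0\subset\NN^c$ be the projection of $\Gamma$.

\begin{lemm}\label{le:count}
We have $\ \limsup_{T\to\infty}c!\,T^{-c}\,\#\{\mu\in\Gamma_0:\ell(\mu)<T\}\le\vol(v)$.
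\end{lemm}

\begin{proof}
Let $\mu\in\Gamma_0$. By Lemma \ref{le:lower} with $\fa=R$, some $g\in R_\kk$ has $\ini(g)=(\mu,0)$. Then $g|_{u=0}\in\kk[[s]]$ has leading exponent $\mu$. The subscheme $\{u=0\}\subset U_\kk$ is the geometric generic fiber of $t$, so $g|_{u=0}$ lies in $\cO_{\Sigma,p}$. Elements of $\cO_{\Sigma,p}$ with distinct leading exponents of weight less than $T$ are linearly independent modulo $\{v\ge T\}$.
\end{proof}

As a first application, we recover a known comparison between closed and non-closed points (cf. \cite{Kim}).

\begin{coro}\label{co:semi}
If $W\subsetneq X$ is a subvariety through $x$, then $\theta(x,X,\Delta)\le\theta_W$.
\end{coro}

\begin{proof}
We may assume $\dim W\ge1$. Apply the construction to $Y=X$ and $Z=W$. The colength of $\{\nu\ge T\}$ at $x'$ is the number of $\gamma\in\Gamma$ with $w(\gamma)<T$. Since $\Gamma\subset\Gamma_0\times\NN^z$, Lemma \ref{le:count} gives $\vol(\nu)\le\vol(v)$. By \eqref{eq:lct} and {\bf N3}, the density at $x'$ is at most $\theta_W+\epsilon$.

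By {\bf N6}, the density is greater than $\theta(x,X,\Delta)-\epsilon$ on a non-empty open set $W^\circ\subset W$. Choose a countable algebraically closed field over which $X,\Delta,W$ and $W^\circ$ are defined. The point $x'$ lies over the generic point of $W$, so an isomorphism $\kk\cong\CC$ over that field takes it to a point of $W^\circ$. Hence $\theta(x,X,\Delta)\le\theta_W+2\epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

\section{Proving Theorem \ref{th:main}}

We keep the notation of Section 4 and assume now that $\pi(Z)=x$. Then $x'$ is the base change of $x$. Write $\theta=\theta(x,X,\Delta)$, and let $\cO$ be the local ring of $X_\kk$ at this point.

Let us check that {\bf N7} applies. The valuation $\ini$ has one-dimensional leaves. The group $\Lambda$ generated by $\Gamma$ has rank $n$, since $\phi$ is generically finite. We have $|\ini(g)|\le r_1\ord_y(g)$ for some constant $r_1$, and $\ord_y$ restricts to a multiple of a divisorial valuation centered at $x$. So \eqref{eq:good} follows from Izumi's theorem \cite{Re}.

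By Lemma \ref{le:lower}, $\Lambda=\Lambda_0\times\ZZ^z$, where $\Lambda_0$ is generated by $\Gamma_0$. We normalize the measure on $\RR^c$ so that $\Lambda_0$ has covolume one. The same lemma shows that the cone $K$ of $\Gamma$ is stable under $(\mu,\alpha)\mapsto(\mu,0)$. Its projection $C$ is the cone of $\Gamma_0$. A semigroup has asymptotic density one among the points of its lattice which lie in its cone \cite[Section 1]{KK12}. Thus Lemma \ref{le:count} says
\begin{equation}\label{eq:sigma}
\int_Ce^{-\ell}\le\vol(v).
\end{equation}

Let $v_0$ be a minimizer of \eqref{eq:theta} over $\CC$, scaled so that $A_{X,\Delta}(v_0)=n$. Let $\fa_m\subset\cO$ be the extension of the ideal $\{v_0\ge m\}\subset R$. Then
$$e(\fa_\bullet)=\theta,\qquad\lct(\fa_\bullet)\le n.$$
Put $P=P(\fa_\bullet)$. We have $0\notin P$, since otherwise $P=K$ and $\theta=0$. Define
$$G(\xi)=\sup\{r>0:\xi\in rP\}\quad\text{for }\xi\in K\setminus\{0\},\qquad G(0)=0.$$
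This function is finite, homogeneous of degree one and positive away from $0$, and $\{G<1\}=K\setminus P$. By {\bf N7},
\begin{equation}\label{eq:thetaG}
\theta=n!\,\vol\{G<1\}=\int_Ke^{-G}.
\end{equation}
The ideals $\fa_m$ come from $R$. By Lemma \ref{le:lower}, $P$ is stable under $(\mu,\alpha)\mapsto(\mu,0)$. Being convex, it is stable under $(\mu,\alpha)\mapsto(\mu,r\alpha)$ for $0\le r\le1$. Hence $G$ satisfies \eqref{eq:mono}.

The other hypothesis of Proposition \ref{pr:cone} is a form of the K-semistability of the minimizer, proved by Xu and Zhuang \cite{XZ}. We derive it from {\bf N4} as they do.

\begin{lemm}\label{le:moment}
The function $G$ satisfies \eqref{eq:moment}.
\end{lemm}

\begin{proof}
Fix $\lambda>0$, and put $\fb_m=\{\nu\ge m/\lambda\}$ and $\fc_m=\sum_i\fa_i\cap\fb_{m-i}$. By \eqref{eq:lct} and {\bf N4}, $\lct(\fc_\bullet)\le(1+\lambda)n$. We claim that
\begin{equation}\label{eq:incl}
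\{G+\lambda w>1\}\subset P(\fc_\bullet).
\end{equation}
Given $\xi$ in the left side, choose a rational $r\in(0,1)$ with $r<G(\xi)$ and $r+\lambda w(\xi)>1$. Then $\xi/r\in P$, so $\xi/r=\lim_j\ini(g_j)/i_j$ for some $g_j\in\fa_{i_j}$. Replacing the $g_j$ by powers, we may assume that $m_j=i_j/r$ is an integer. Then $\ini(g_j)/m_j\to\xi$. For large $j$ we have $\lambda\nu(g_j)\ge(1-r)m_j=m_j-i_j$, so $g_j\in\fc_{m_j}$. This proves the claim.

By {\bf N3}, {\bf N7} and \eqref{eq:incl},
$$(1+\lambda)^{-n}\,\theta\ \le\ e(\fc_\bullet)\ \le\ \int_Ke^{-G-\lambda w}.$$
Subtracting this from \eqref{eq:thetaG}, we get
$$\int_K\frac{1-e^{-\lambda w}}\lambda\,e^{-G}\ \le\ \frac{1-(1+\lambda)^{-n}}\lambda\,\theta.$$
Now let $\lambda\to0$ and apply Fatou's lemma.
\end{proof}

Proposition \ref{pr:cone}, together with \eqref{eq:thetaG}, \eqref{eq:sigma} and \eqref{eq:v}, gives
\begin{equation}\label{eq:final}
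\theta\le b(n,z)\int_Ce^{-\ell}\le b(n,z)\,\vol(v)\le b(n,z)\,(\theta_Z+\epsilon).
\end{equation}
Since $\epsilon$ is arbitrary, Theorem \ref{th:main} is proved.

We also record what equality implies.

\begin{prop}\label{pr:equal}
In Theorem \ref{th:main}, assume that $\Delta_Y=0$ and $\theta=b(n,z)$. Then $Y$ is smooth at the generic point of $Z$, and $\ord_Z$ is a minimizer of \eqref{eq:theta}.
\end{prop}

\begin{proof}
We must have $\theta_Z=1$, so smoothness follows from {\bf N1}. Run the argument with $s_1,\dots,s_c$ generating the ideal of $Z$ and $\ell(\mu)=|\mu|$. Then $\vol(v)=1$, and the first inequality in \eqref{eq:final} is an equality. By Proposition \ref{pr:cone}, $G=\frac nc\ell$ almost everywhere. The convex set $P$ is the closure of its interior, so $P\subset\{\ell\ge c/n\}$.

Let $g\in R$ be non-zero. Its leading form along $Z$ is defined over $\CC$, so it does not vanish at the generic point $y$. Hence $\ini(g)=(\mu,0)$ with $|\mu|=\ord_Z(g)$. It follows that $v_0(g)\ge m$ implies $\frac nc\ord_Z(g)\ge m$. So the valuation $\frac nc\ord_Z$ has volume at most $\theta$ on $X$. Its log discrepancy is $n$, and it is therefore a minimizer.
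\end{proof}

\section{Proving Theorem \ref{th:fact}}

For a Weil divisor $D$ on a klt pair, the algebra $\bigoplus_{j\ge0}\cO_X(jD)$ is finitely generated \cite{BCHM}. Its $\Proj$ is a normal variety $Y_D$ with a small projective morphism to $X$. This morphism is an isomorphism wherever $D$ is $\QQ$-Cartier, and the transform of $D$ is $\QQ$-Cartier and relatively ample \cite[Lemma 6.2]{KM}. Since the morphism is small, the induced boundary on $Y_D$ is effective.

The following is the usual dimension estimate for the two sides of a flip (cf. \cite[Lemma 5-1-17]{KMM}).

\begin{lemm}\label{le:flip}
Suppose that $D$ is $\QQ$-Cartier on $X\setminus\{x\}$ but not at $x$. Then the fiber over $x$ of $Y_D$ or of $Y_{-D}$ has dimension at least $\lfloor n/2\rfloor$.
\end{lemm}

\begin{proof}
Replace $D$ by a multiple, so that it is Cartier away from $x$ and the algebras of $D$ and $-D$ are generated in degree one. The product of fractional ideals $J=\cO_X(D)\cdot\cO_X(-D)$ is then an $\fm$-primary ideal. Both factors generate invertible sheaves on the main component $V$ of $Y_D\times_XY_{-D}$. Hence $J\cO_V$ is invertible, and the fiber of $V$ over $x$ has dimension $n-1$. This fiber lies in the product of the two fibers in question, so one of them has dimension at least $(n-1)/2$.
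\end{proof}

We begin with (3). Let $W$ be the given component. On its transversal germ, which has dimension $m$, the divisor $D$ fails to be $\QQ$-Cartier exactly at the closed point. By Lemma \ref{le:flip}, a small modification of this germ contracts a subvariety $Z$ of dimension $\lfloor m/2\rfloor$ to that point. We have $\theta_Z\le1$ by {\bf N1}. Corollary \ref{co:semi} and Theorem \ref{th:main} give $\theta\le\theta_W\le\beta_m$.

Next we show that
\begin{equation}\label{eq:num}
\beta_3=\tfrac{16}{27},\qquad\beta_m\le\tfrac12\quad\text{for }m\ge2,\ m\ne3.
\end{equation}
For $m=2,\dots,7$ the values are
$$\frac12,\quad\frac{16}{27},\quad\frac{27}{64},\quad\frac{1458}{3125},\quad\frac{10}{27},\quad\frac{327680}{823543}.$$
In general,
$$\sum_{i=1}^z\log\Big(1-\frac im\Big)\le\int_0^z\log\Big(1-\frac rm\Big)dr=-z-(m-z)\log\Big(1-\frac zm\Big),$$
which gives $b(m,z)\le(z+1)^ze^{-z}/z!$. This bound decreases with $z$, because the ratio of consecutive terms is $e^{-1}(1+\frac1{z+1})^{z+1}$. At $z=4$ it equals $625/(24e^4)<1/2$. This covers $m\ge8$.

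Now (1) follows. If $\theta>16/27$, every Weil divisor is $\QQ$-Cartier at $x$ by (3) and \eqref{eq:num}. It is then Cartier by {\bf N5}.

For (2), assume $\theta>1/2$. Klt singularities are Cohen-Macaulay, so by {\bf N5} it is enough to show that $K_X$ is $\QQ$-Cartier at $x$. Suppose it is not. By (3) and \eqref{eq:num}, a component through $x$ of the locus where $K_X$ is not $\QQ$-Cartier has codimension three. By Corollary \ref{co:semi}, we may pass to its transversal germ. So we may assume that $X$ is an affine threefold and that $K_X$ fails to be $\QQ$-Cartier only at $x$.

Let $\pi:Y=Y_{-K_X}\to X$. Its exceptional locus is the one-dimensional fiber over $x$. Let $q$ be a point of this fiber. A valuation centered at $q$ has no larger volume on $X$ than on $Y$, so
$$\theta(q,Y)\ge\theta(q,Y,\Delta_Y)\ge\theta(x,X,\Delta)>\tfrac12.$$
By {\bf N5}, $K_Y$ is Cartier at $q$, and so $Y$ is canonical there. It is even terminal. Indeed, a crepant divisor centered at $q$ would give $\theta(q,Y)\le b(3,2)=1/3$ by Theorem \ref{th:main}. One centered on a curve through $q$ would give $\theta(q,Y)\le b(2,1)=1/2$ by the same theorem and Corollary \ref{co:semi}. Thus $Y$ has only isolated hypersurface singularities along the fiber \cite[Corollary 5.38]{KM}.

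Since $R^1\pi_*\cO_Y=0$, a component $B$ of the fiber is a smooth rational curve. It meets the smooth locus of the local complete intersection $Y$. By \cite[Theorem II.1.3]{Ko}, the space of maps $\PP^1\to Y$ has dimension at least $-K_Y\cdot B+3\ge4$ at the inclusion of $B$. So $B$ moves. This is impossible, since $Y$ contains only finitely many complete curves. Theorem \ref{th:fact} is proved.

\begin{proof}[Proof of Corollary \ref{co:ODP}]
Suppose $\theta(x,X,\Delta)\ge2(1-1/n)^n$. Then $K_X$ is $\QQ$-Cartier at $x$. For $n\ge3$ this follows from Theorem \ref{th:fact}(2), and for $n=2$ it holds on every klt surface. So $X$ is klt at $x$. Evaluating \eqref{eq:theta} on a minimizer for $(X,0)$ gives $\theta(x,X,\Delta)\le\theta(x,X)$, with strict inequality if $x$ lies on $\Delta$. By \cite[Theorem 1.1]{OAI}, $\theta(x,X)\le2(1-1/n)^n$, with equality exactly at an ordinary double point.
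\end{proof}

\section{Proving Theorem \ref{th:SE}}

The metric cone over $M$, with its vertex $x$, is a normal affine variety $X=\Spec R$. It is klt, and smooth away from $x$. The Reeb field generates a torus action and defines a weight valuation $v_0$. This valuation minimizes \eqref{eq:theta}, and
$$\theta(x,X)=\Vol(M)/\Vol(S^{2n-1})$$
(see \cite{MSY,CS,LiXu}).

Choose a one-parameter subgroup which grades $R$ positively. The quotient of $X\setminus\{x\}$ by it is a projective variety $S$ of Fano type with quotient singularities, and it carries an ample $\QQ$-divisor $L$ with $R=\bigoplus_jH^0(S,\lfloor jL\rfloor)$. We have $H^1(S,\QQ)=0$ and $H^2(S,\QQ)=\Cl(S)_\QQ$. The Gysin sequence then gives
$$H^2(M,\QQ)\cong\Cl(S)_\QQ/\QQ L\cong\Cl(R)_\QQ\cong\Cl(\cO_{X,x})_\QQ.$$
So $b_2(M)>0$ means that some Weil divisor $D$ is not $\QQ$-Cartier at $x$. It is Cartier elsewhere, and the inequality follows from Theorem \ref{th:fact}(3).

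From now on let $n=2k+1$. On the cone over $(\PP^k\times\PP^k,\cO(1,1))$, the degree valuation has log discrepancy $k+1$ and volume $\binom{2k}k$. So the density of this cone is
$$\binom{2k}k\Big(\frac{k+1}{2k+1}\Big)^{2k+1}=\beta_n.$$
Conversely, assume $\theta(x,X)=\beta_n$. We identify $X$ in two steps.

\medskip\noindent
{\bf Step 1}: \emph{a family of projective spaces.} We may take $D$ to be invariant under the torus. After changing its sign if necessary, the fiber of $\pi:Y=Y_D\to X$ over $x$ contains a subvariety $Z$ of dimension $k$. By Proposition \ref{pr:equal} and {\bf N2}, $Y$ is generically smooth along $Z$, and $v_0$ is a multiple of $\ord_Z$. In particular $Z$ is unique, so it is an irreducible component of the fiber.

It also follows that the Reeb field is quasi-regular, and that $\ord_Z$ is the degree valuation of the resulting $\CC^*$-action. We take $S$ and $L$ to be defined by this action. Let $\Delta_S$ be the orbifold divisor. Since $A_X(\ord_Z)=k+1$ and $\theta=\beta_n$,
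\begin{equation}\label{eq:S}
-(K_S+\Delta_S)\sim_\QQ(k+1)L,\qquad L^{2k}=\binom{2k}k.
\end{equation}
The pair $(S,\Delta_S)$ is K\"ahler-Einstein, hence K-polystable \cite{Be}.

The group $\CC^*$ acts with weight $j$ on the $j$-th graded piece of $\ord_Z$. Therefore it fixes $Z$ pointwise, and at a general point of $Z$ all the normal weights are one. By the theorem of Bia\l ynicki-Birula \cite{BB}, the points of $Y$ attracted to a small open set $Z^\circ\subset Z$ form an open subset $Z^\circ\times\CC^{k+1}$, with the scalar action on the second factor. Choose $Z^\circ$ disjoint from the other components of the fiber. These components are closed and invariant, so the open subset meets the fiber only in its zero section. Passing to the quotient, we find an open subset $Z^\circ\times\PP^k\subset S$ disjoint from $\Delta_S$.

Let $F\cong\PP^k$ be a fiber of this product. It lies in the smooth locus of $S$, its normal bundle is trivial, and $L|_F=\cO(1)$.

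\medskip\noindent
{\bf Step 2}: \emph{degenerating along $F$.} We use the estimate of Li and Miao \cite{LM} for submanifolds with trivial normal bundle. Let $E$ be the exceptional divisor of the blow-up of $F$, or $F$ itself if $k=1$. Its log discrepancy is $k$. When $jL$ is Cartier, taking leading forms along $F$ gives an injection
\begin{equation}\label{eq:gr}
\gr_E^i H^0(S,jL)\ \hookrightarrow\ H^0(\PP^k,\cO(j))\otimes{\rm Sym}^i\,\CC^k.
\end{equation}
Counting dimensions and using \eqref{eq:S}, we get $\vol(L-rE)\ge L^{2k}(1-r^k)$. The valuative criterion for K-semistability \cite{Fu19,Li17} now reads
$$k\ \ge\ \frac{k+1}{L^{2k}}\int_0^\infty\vol(L-rE)\,dr\ \ge\ (k+1)\int_0^1(1-r^k)\,dr\ =\ k.$$

So both inequalities are equalities. The second gives $\vol(L-E)=0$, and hence the left side of \eqref{eq:gr} vanishes for $i>j$. By the first and \cite[Theorem 4.1]{BX}, $E$ induces a special test configuration with vanishing Futaki invariant. K-polystability forces it to be a product. Thus, for sufficiently divisible $d$, the ring
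$$R'=\bigoplus_{j\in d\NN}\ \bigoplus_{0\le i\le j}\gr^i_EH^0(S,jL)$$
is generated in degree $j=d$, and $\Proj R'\cong S$ with polarization $dL$.

By \eqref{eq:gr}, $R'$ is a graded subring of $\bigoplus_{j\in d\NN}H^0(\PP^k\times\PP^k,\cO(j,j))$. So a linear subsystem of $|\cO(d,d)|$ defines a dominant rational map $\PP^k\times\PP^k\dashrightarrow S$. By \eqref{eq:S}, the degree of the image equals the top self-intersection number of $\cO(d,d)$. As $\cO(d,d)$ is ample, this is possible only if the subsystem has no base points and the map has degree one. The map is then finite and birational onto a normal variety, so it is an isomorphism.

We conclude that $S=\PP^k\times\PP^k$ and $L\sim_\QQ\cO(1,1)$. By \eqref{eq:S}, $\Delta_S=0$, so $L$ is integral and equal to $\cO(1,1)$. The K\"ahler-Einstein metric on $S$ is unique up to automorphisms \cite{BM}. Hence $M$ is the homogeneous circle bundle, and the proof of Theorem \ref{th:SE} is complete.

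\end{document}
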